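# Quantum Graphs: The form factor of the complete graph at all times

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the bond-scattering matrix of the fully connected quantum graph with $V$ vertices and independent CUE vertex-scattering matrices. Kottos and Schanz found numerically that its form factor approaches the random-matrix prediction, with deviations that survive averaging. We prove convergence at every integer time, without smoothing, and determine the deviations. At any fixed multiple $\tau\ne0,1$ of the Heisenberg time $N=V(V-1)$, the error is $O(V^{-cV})$. The leading deviations occur at the first time step and in an oscillating peak of height $5.09\ldots/N$ at the Heisenberg time. We find their profile with an error of optimal order. This proves the Andreev–Altshuler formula for the ensemble, including its oscillatory term.

## 1 Introduction

Quantum graphs [1] are a standard testing ground for the conjecture that chaotic systems have random-matrix spectral statistics [2]. Kottos and Schanz [3] introduced an ensemble in which the bond lengths are fixed and the vertex-scattering matrices are random. For fully connected graphs their numerical form factor approached that of the circular ensembles, even with equal bond lengths. They noticed systematic deviations at finite size and reduced the average to a sum over orbit pairs, which they left unevaluated.

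Later periodic-orbit work gave the first terms of the short-time expansion [4]. Supersymmetry gave the universal correlation functions [5,6], though not as a mathematical proof; see the review [7]. Loop equations have recently yielded the limiting point process of several Hermitian ensembles [8]. For the ensemble of [3], the strongest rigorous result we know is due to Maltsev and Osman [9]. They obtain the random-matrix variance of linear statistics in wave-number windows much wider than $V^{-1/2}$. This involves orbits of period $n\ll N^{1/4}$, where $N$ is the number of directed bonds and the Heisenberg time is $n=N$.

Here we treat all $n$ for CUE vertices. The form factor agrees with that of the CUE beyond all orders in $1/V$, except near $n=0$ and $n=N$, and in these two regions we compute the correction. Its form is the one predicted by Andreev and Altshuler [10] and by Bogomolny and Keating [11].

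Several of our tools are borrowed. The Fock-space description of unitary averages and its coherent states underlie Zirnbauer's color-flavor transformation [12]; see also [13]. Nonnenmacher and Zirnbauer [14] expanded correlations of spectral determinants in characters of $U(N)$. Our last step uses the polynomial method of [15], which was applied to such characters in [16]. The new ingredient is a bound on the averaged characters that is uniform in the size of the representation.

Section 2 defines the ensemble. Section 3 discusses its classical dynamics and its short orbits. The main theorem is stated and proved in Section 4, and Section 5 contains our conclusions.

## 2 Quantum Graphs: The Ensemble

The fully connected graph has $V$ vertices of valency $d=V-1$ and no loops. There are $N=Vd$ directed bonds $b=(u,v)$, $u\ne v$. We call the bonds $(u,\cdot)$ *row* $u$ and the bonds $(\cdot,v)$ *column* $v$. The corresponding coordinate projections on $\mathbb C^N$ are $X_u$ and $Y_v$.

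Up to conjugation, the bond-scattering matrix is
$$S_B=\Sigma PD .$$
The diagonal unitary $D$ contains the phases accumulated along the bonds, and $P$ reverses each bond. The matrix $\Sigma=\bigoplus_u\sigma^{(u)}$ acts on row $u$ by the vertex-scattering matrix $\sigma^{(u)}$. The $\sigma^{(u)}$ are independent and Haar distributed in $U(d)$, and $\langle\cdot\rangle$ denotes their average.

The diagonal matrix $PDP$ can be absorbed into $\Sigma$ without changing its law. We therefore put $D=1$. All results hold for every wave number, every choice of bond lengths and every magnetic flux.

Below, $c$ and $C$ are positive constants independent of $V$ and of time, which may change from line to line. We assume $V\ge V_0$, where $V_0$ is a sufficiently large absolute constant.

## 3 Short periodic orbits and classical dynamics

Since $\langle|\sigma^{(u)}_{vv'}|^2\rangle=1/d$, the averaged classical dynamics is the simple random walk on the graph. Its evolution operator has the eigenvalue $1$, and its other nonzero eigenvalues are $d$ copies of $\nu=-1/d$. In [10,11] the oscillating part of the pair correlation is multiplied by a ratio of classical spectral determinants. Here this ratio is
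$$\frac{(1-\nu)^{2d}}{|1-\nu e^{\mathrm i\theta}|^{2d}}\longrightarrow e^{\omega},\qquad \omega=2-2\cos\theta .\tag{1}$$

We need two facts about short orbits. For a partition $\rho$, let $p_\rho=\prod_i\operatorname{tr}S_B^{\rho_i}$, and let $z_\rho$ be the order of the centralizer of a permutation of cycle type $\rho$. We also write
$$(d)_\lambda=\prod_{(i,j)\in\lambda}(d+j-i).$$

**Lemma 1.** *Let $|\rho|,|\rho'|\le s$.*

*(a) As $V\to\infty$, $\langle p_\rho\bar p_{\rho'}\rangle$ tends to $z_\rho$ if $\rho=\rho'$ has no part equal to $1$, and to $0$ otherwise.*

*(b) For $d\ge s$, the product $\langle p_\rho\bar p_{\rho'}\rangle\prod_{|k|<s}(d+k)^s$ is a polynomial in $d$.*

*Proof.* There are no loops, so $\operatorname{tr}S_B=0$ and we may exclude parts equal to $1$. Expand $p_\rho$ over tuples of closed walks of total length $n=|\rho|$. By invariance under bond phases, two tuples are correlated only if they use each directed bond equally often. Each tuple thus has $O_s(1)$ partners, and by Hölder's inequality each pair contributes $O_s(d^{-n})$.

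Only $O_s(V^{n-1})$ tuples repeat a vertex. Each of the other $V^n(1+o(1))$ tuples has $z_\rho$ partners if $\rho'=\rho$, and none otherwise. These pairs contribute exactly $d^{-n}$ each, which proves (a).

By the Weingarten formula [17], the average at a vertex visited $k\le d$ times is a linear combination of the $1/(d)_\lambda$ with $\lambda\vdash k$. Its coefficients depend only on the coincidences among the indices. The product over vertices therefore has denominators with at most $s$ factors $d+k$, $|k|<s$. The number of walks with a given coincidence pattern is a polynomial in $V$. This proves (b). ∎

## 4 The spectral statistics of $S_B$

The form factor is $K(n/N)=F(n)/N$, where
$$F(n)=\langle|\operatorname{tr}S_B^n|^2\rangle ,\qquad n\ge1 .$$
For the CUE one has $F(n)=\min(n,N)$. The pair correlation $R_2$ of the eigenphases $\theta_l$ is defined by
$$\Big\langle\sum_{l\ne l'}\phi(\theta_l-\theta_{l'})\Big\rangle=\int\phi(\theta)R_2(\theta)\,\frac{d\theta}{2\pi}.$$
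For $r\in\mathbb Z$ put
$$\kappa_r=(-1)^r\sum_{s>|r|}\frac1{s!}\binom{2s-2}{s-1+r},\qquad\text{so that}\qquad\sum_r\kappa_re^{\mathrm ir\theta}=\frac{e^\omega-1}{\omega}.\tag{2}$$

**Theorem.** *There are constants $c,C,V_0$ such that the following hold for all $V\ge V_0$.*

*(a) For every $n\ge1$, with $m=\min(n,|n-N|)$,*
$$|F(n)-\min(n,N)|\le C\,(1+m/V)^{-cV}.\tag{3}$$

*(b) The deviations satisfy*
$$\sum_{n=1}^\infty\big|F(n)-\min(n,N)+\delta_{n,1}-\kappa_{n-N}\big|\le\frac CV.\tag{4}$$

*(c) The pair correlation is a continuous function and, uniformly in $\theta$,*
$$R_2(\theta)=N^2-2\cos\theta-\frac2\omega+\frac{2e^{\omega}\cos N\theta}{\omega}+O(1/V).\tag{5}$$

For $n/N\to\tau\in(0,\infty)\setminus\{1\}$, part (a) gives $K(n/N)=\min(n/N,1)+O(V^{-cV})$. The series (2) gives $\kappa_0=5.09\ldots$ and $\kappa_{\pm1}=-2.83\ldots$, and $\kappa_0$ is the largest of the $|\kappa_r|$. Hence
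$$\sup_{n\ge1}\big|K(n/N)-\min(n/N,1)\big|=\frac{\kappa_0+O(1/V)}{N}.$$
The rate in (4) is optimal, because the orbits of period two give $F(2)=2+2/d$. The factor $e^\omega$ in (5) is the classical ratio (1).

### 4.1 Expansion in characters

For $0\le j,j'<s$ with $j+j'\le N-2$, let $\chi_\mu$ be the irreducible character of $U(N)$ with highest weight
$$\mu=\big(s-j,\;1^{j},\;0,\dots,0,\;(-1)^{j'},\;-(s-j')\big).$$
Here exponents denote repeated entries. Put $t(s;j,j')=\langle\chi_\mu(S_B)\rangle$, and put $t=0$ for all other triples. Then
$$F(n)=\min(n,N)+\sum_{j,j'\ge0}(-1)^{j+j'}\big[t(n;j,j')-t(n-N+1+j+j';j,j')\big].\tag{6}$$

To see this, write $|\operatorname{tr}S_B^n|^2=N+\sum_{l\ne l'}e^{\mathrm in(\theta_l-\theta_{l'})}$. Multiply by the Vandermonde determinant, whose exponents are $0,\dots,N-1$. The second term becomes a sum of determinants in which two distinct exponents $i,k$ are replaced by $i+n,\,k-n$.

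If $k=i+n$, the two exponents are merely exchanged. There are $\max(N-n,0)$ such terms, each with sign $-1$, and with the constant $N$ they give $\min(n,N)$. Any other term vanishes unless $i+n\ge N$ and $k-n<0$. By Weyl's character formula the remaining terms are as follows.

- For $i>k$ we obtain $(-1)^{j+j'}\chi_\mu$ with $j=N-1-i$, $j'=k$ and $s=n$.
- For $i<k$ we obtain $-(-1)^{j+j'}\chi_\mu$ with $j=N-1-k$, $j'=i$ and $s=n-N+1+j+j'$.

This proves (6). The main work is the following estimate, which is proved in Sections 4.2–4.4.

**Proposition.** *For all $V\ge V_0$ and all $s,j,j'$,*
$$|t(s;j,j')|\le C(1+s/V)^{-cV}.\tag{7}$$

Part (a) follows from it. The first family in (6) has $s=n$, and the second has $s>|n-N|$ because $0\le j+j'\le2s-2$. Each family contains at most $s^2$ terms for a given $s$. Finally, $\sum_ss^2(1+s/V)^{-cV/2}$ decreases with $V$ and is finite for large $V$. Summing (7) over $s\ge m$ therefore gives (3), with $c$ halved.

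### 4.2 The average as a trace in Fock space

Attach to each bond creation operators $a^\dagger_{b,i}$ and $\tilde a^\dagger_{b,i}$, bosonic for $i=0$ and fermionic for $i=1$. Let $\Omega$ be the vacuum. The group $U(N)$ acts on the $a^\dagger$ by the defining representation and on the $\tilde a^\dagger$ by its dual. In all states used below the numbers of $a$- and $\tilde a$-particles agree. We call this number the *degree* $L$.

Fix $\mu$, write $t=t(s;j,j')$, and number the bonds $1,\dots,N$. The vector
$$(a^\dagger_{1,0})^{s-j-1}a^\dagger_{1,1}\cdots a^\dagger_{j+1,1}\;(\tilde a^\dagger_{N,0})^{s-j'-1}\tilde a^\dagger_{N,1}\cdots\tilde a^\dagger_{N-j',1}\,\Omega$$
has degree $s$ and is a highest weight vector of weight $\mu$. The representation $\mu$ does not occur in lower degree, since the positive entries of any weight sum to at most $L$. Let $Q_\mu$ project on all copies of $\mu$, and let $Q$ project on those of degree $s$.

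The average of $\Sigma$ in Fock space is the projection $\Pi_{\rm r}$ on states invariant under the unitary group of every row. Similarly, $\Pi_{\rm c}=P\Pi_{\rm r}P$ projects on column-invariant states. The operator $Q$ commutes with $P$, $\Pi_{\rm r}$ and $\Pi_{\rm c}$, and $\operatorname{tr}(Q\Pi_{\rm r}P)$ is a positive integer multiple of $t$. Using $P\Pi_{\rm r}=\Pi_{\rm c}P\Pi_{\rm r}$, we find
$$|t|\le|\operatorname{tr}(PQ\Pi_{\rm r}\Pi_{\rm c})|\le\|Q\Pi_{\rm r}\Pi_{\rm c}\|_1 ,\tag{8}$$
where $\|\cdot\|_1$ is the trace norm.

To describe the invariant states, define for a diagonal matrix $X$
$$A^{ii'}(X)=\sum_bX_{bb}\,a^\dagger_{b,i}\tilde a^\dagger_{b,i'} .$$
Consider polynomials in two commuting variables $z^{00},z^{11}$ and two anticommuting variables $z^{01},z^{10}$. We declare the monomials $f$ orthogonal, with $\|f\|^2=f!$, the product of the factorials of the exponents. If $X$ projects on $d$ bonds, put $\Gamma_df=f(A(X))\Omega$. By the first fundamental theorem of invariant theory [18], these vectors span the $U(d)$-invariant states on those bonds.

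View a polynomial of degree $k$ as a graded-symmetric tensor in $(\mathbb C^{1|1}\otimes\mathbb C^{1|1})^{\otimes k}$. Wick's theorem gives
$$\Gamma_d^*\Gamma_d=\sum_{\pi\in S_k}d^{\,\mathrm{cycles}(\pi)}\,\pi ,$$
where $\pi$ permutes the first superscripts, with the graded signs. This central element acts as $(d)_\lambda$ on the component of type $\lambda\vdash k$ [19]. Only hook shapes $\lambda$ occur in $(\mathbb C^{1|1})^{\otimes k}$ [20]. We draw two conclusions.

**(I)** Every nonzero eigenvalue of $\Gamma_d^*\Gamma_d$ in degree $k$ is at least $(d/e)^k$. This follows from the hook shape and from $d!/(d-l)!\ge(d/e)^l$ for $l\le d$.

**(II)** Let $\Pi$ project on the $U(d)$-invariant states. Let $O$ project on the states in which only $d'$ prescribed bonds may be occupied. Then $O\Gamma_d=\Gamma_{d'}$, so the eigenvalues of $\Pi O\Pi$ on the invariant states are the ratios $(d')_\lambda/(d)_\lambda$.

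Taking one copy of $\Gamma_d$ for each row gives a map $\Gamma_{\rm r}$, defined on polynomials in $4V$ variables, whose image spans the range of $\Pi_{\rm r}$. We define $\Gamma_{\rm c}$ in the same way for the columns. The *pattern* of a monomial lists its degrees at the $V$ vertices. We write $\alpha$ for row patterns, $\beta$ for column patterns, and $\alpha!=\prod_u\alpha_u!$. The projection $\Pi_{\rm c}$ splits as $\sum_\beta\Pi_\beta$. Only patterns of total degree $s$ contribute to (8), and all sums below are restricted to these.

### 4.3 Small and intermediate representations

The operators $A^{ii'}(1)$ commute with $U(N)$, and $\mu$ does not occur in degree $s-1$. Hence $QA^{ii'}(1)=0$. Let $\hat\Gamma_{\rm c}$ be obtained from $\Gamma_{\rm c}$ by replacing each $Y_v$ with $\hat Y_v=Y_v-1/V$. Then
$$Q\Gamma_{\rm c}=Q\hat\Gamma_{\rm c}.$$
This replacement removes the classical equilibrium mode.

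Let $f,f'$ be monomials with patterns $\alpha,\beta$. Wick's theorem expresses $(\Gamma_{\rm r}f,\hat\Gamma_{\rm c}f')$ as a sum over pairs of permutations. Each nonzero term is, up to sign, a product over cycles of traces $\operatorname{tr}(X_{u_1}\hat Y_{v_1}\cdots X_{u_k}\hat Y_{v_k})$. Such a trace vanishes unless all $u_i$ equal some $u$. In that case
$$|\operatorname{tr}X_u\hat Y_v|\le\delta_{uv}+\frac1V,\qquad|\operatorname{tr}X_u\hat Y_{v_1}\cdots\hat Y_{v_k}|\le\sum_v\prod_{i=1}^k\Big(\delta_{vv_i}+\frac1V\Big).$$
The first bound is where the completeness of the graph enters.

There are $k!\,(k-1)!$ ways to join $k$ row factors and $k$ column factors into one cycle. The exponential formula therefore gives $|(\Gamma_{\rm r}f,\hat\Gamma_{\rm c}f')|\le\alpha!\,\beta!\,W_{\alpha\beta}$, where $W_{\alpha\beta}$ is the coefficient of $x^\alpha y^\beta$ in
$$\exp\Big[\sum_ux_u(y_u+\bar y)+\sum_{k\ge2}\frac1k\sum_ux_u^k\sum_v(y_v+\bar y)^k\Big],\qquad\bar y=\frac1V\sum_vy_v .\tag{9}$$

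By (I), the pseudo-inverses of $\Gamma_{\rm r}$ and $\Gamma_{\rm c}$ have norm at most $(e/d)^{s/2}$ in degree $s$. The trace norm of a matrix is at most the sum of the moduli of its entries. Thus
$$\|Q\Pi_{\rm r}\Pi_\beta\|_1\le\Big(\frac ed\Big)^s\sum_{f,f'}\frac{|(\Gamma_{\rm r}f,\hat\Gamma_{\rm c}f')|}{\sqrt{f!\,f'!}}\le\Big(\frac{16e}d\Big)^s\sum_\alpha\sqrt{\alpha!\,\beta!}\;W_{\alpha\beta}.\tag{10}$$
Here $f'$ runs over the monomials of pattern $\beta$. The last step uses the multinomial bound $\sum_f\sqrt{\alpha!/f!}\le4^s$ for the monomials of a given pattern.

Setting all $y_v=1$ in (9) gives
$$\sum_\beta W_{\alpha\beta}=2^s\prod_u\gamma_{\alpha_u},\qquad\sum_k\gamma_kz^k=\exp\Big(z+V\sum_{k\ge2}\frac{z^k}k\Big).\tag{11}$$
We have $\gamma_0=\gamma_1=1$. For any $\Lambda\ge1$, evaluating the series at $z=\min(\sqrt{k/V},1/2)$ shows that
$$\gamma_k\le(2e^2\sqrt\Lambda)^k\,(V/k)^{k/2},\qquad1\le k\le\Lambda V.\tag{12}$$

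**Small $s$.** Let $s\le V$. Sum (10) over $\beta$ and use $2\sqrt{\alpha!\beta!}\le\alpha!+\beta!$. The sum $\sum\alpha!\,W_{\alpha\beta}$ is given by (11).

The sum $\sum\beta!\,W_{\alpha\beta}$ is no larger. Indeed, it is the mean of the degree-$s$ part of (9) when all $x_u=1$ and the $y_v$ are independent standard exponential variables. For $y_v\ge0$, convexity gives $\sum_v(y_v+\bar y)^k\le2^k\sum_vy_v^k$, and this substitution reproduces the first sum. Hence
$$|t|\le(32e/d)^s\sum_\alpha\prod_u\alpha_u!\,\gamma_{\alpha_u}.$$

By (12) and $\gamma_1=1$,
$$k!\,\gamma_k/V^k\le C^kV^{-1}(s/V)^{\max(k-2,0)/2},\qquad1\le k\le s.$$
At most $2^sV^l/l!$ patterns have $l$ nonzero entries. Splitting the sum over $l$ at $s/4$, we obtain
$$|t|\le C^s\sum_{l\ge1}\frac{(s/V)^{\max(s-2l,0)/2}}{l!}\le\Big(\frac{Cs}V\Big)^{s/4}+\Big(\frac Cs\Big)^{s/4}.$$
For a small absolute constant $\delta>0$ this gives $|t|\le Ce^{-s}$ whenever $s\le\delta V$. So (7) holds in this range.

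**Intermediate $s$.** Let $\delta V\le s\le\Lambda V$, where $\Lambda$ is a constant to be fixed in Section 4.4. Put $l=\lfloor\varepsilon V\rfloor$ with $0<\varepsilon\le1/2$. We divide the patterns $\beta$ into two classes.

If $\beta$ has more than $l$ nonzero entries, then $\beta!\le s!/l!$. By (12), $\sqrt{k!}\,\gamma_k\le C^kV^{k/2}$, and there are at most $2^{s+V}$ patterns $\alpha$. By (10) and (11), this class contributes to (8) at most
$$\Big(\frac{32e}d\Big)^s\sqrt{\frac{s!}{l!}}\;2^{s+V}C^sV^{s/2}\le\frac{C^V}{\sqrt{l!}} .$$
For fixed $\varepsilon$ and $\Lambda$, this is smaller than $e^{-V}$ when $V$ is large.

If $\beta$ has at most $l$ nonzero entries, then in each row at most $l$ prescribed bonds may be occupied. Apply (II) to every row. A nonzero eigenvalue is a product of $s$ positive factors, each at most
$$\frac{l+s}{d+s}\le1-\frac1{3(1+\Lambda)} .$$
Hence $\|\Pi_{\rm r}\Pi_\beta\|\le e^{-s/(6+6\Lambda)}$. Counting monomials, the ranks of these $\Pi_\beta$ sum to at most $\binom Vl\binom{s+4l}{4l}$. We choose $\varepsilon$ so small that this number is at most $e^{\delta V/(12+12\Lambda)}$.

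Together the two classes give $|t|\le Ce^{-cV}$. This proves (7) for $s\le\Lambda V$.

### 4.4 Large representations

The operators $A^{00}$, $A^{11}$ and their adjoints generate a unitary action of $G=SU(1,1)\times SU(2)$ on each bond. Acting with the same $g\in G$ on a set of bonds commutes with the unitary group of that set.

We recall the standard properties of the coherent states [21]. On one bond, $g\Omega$ contains a geometrically distributed number of boson pairs, with mean $w_0(g)$. Independently, it contains one fermion pair with probability $w_1(g)$, and otherwise none. Both means are invariant under $g\mapsto g^{-1}$. We normalize the Haar measure so that $(w_0,w_1)$ is distributed according to Lebesgue measure on $[0,\infty)\times[0,1]$, and we put $w=w_0+w_1$.

**Resolution of $\Pi_{\rm c}$.** The invariant states of one column are generated by $A^{00}$ and $A^{11}$ from the four vectors
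$$\Omega,\qquad A^{01}\Omega,\qquad A^{10}\Omega,\qquad A^{01}A^{10}\Omega .$$
They therefore form at most four irreducible representations of $G$. Each has a unit lowest weight vector $\xi$ of degree $k\le2$, with $SU(1,1)$ lowest weight $(d+k)/2$ and spin $(d-k)/2$. Its projection is
$$(d+k-1)(d-k+1)\int|g\xi\rangle\langle g\xi|\,dg,$$
and the prefactor is at most $d^2$. In the state $g\xi$, the degree is distributed as $k$ plus a sum of independent variables: $d+k$ geometric ones with mean $w_0(g)$, and $d-k$ Bernoulli ones with mean $w_1(g)$.

Insert this resolution for each column into the trace in (8). With $\Psi=\bigotimes_vg_v\xi_v$, we obtain
$$|t|\le d^{2V}\sum_{\xi_1,\dots,\xi_V}\int\|Q\Psi\|\,\|\Pi_{\rm r}\Psi\|\prod_vdg_v.\tag{13}$$
Put $w_{vv'}=w(g_v^{-1}g_{v'})$ and
$$Z=\min_v\prod_{v'\ne v}(1+w_{vv'}).$$
Let $v_0$ attain the minimum. We show that the second norm in (13) is small when $Z$ is large, and that the first is small otherwise.

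**The norm $\|\Pi_{\rm r}\Psi\|$.** Suppose two bonds of one row are in the states $g_v\Omega$ and $g_{v'}\Omega$. Applying $g_v^{-1}$ to both empties the first bond. By (II) with $d=2$ and $d'=1$, the squared norm of their $U(2)$-invariant part is at most the mean of $1/(1+L)$ in the one-bond state $g_v^{-1}g_{v'}\Omega$. This mean is at most
$$\min\Big(\frac{\log(1+w_0)}{w_0},\,1-\frac{w_1}2\Big)\le\min_{i=0,1}(1+w_i)^{-1/2}\le(1+w_{vv'})^{-1/4},\tag{14}$$
where $w_0,w_1$ are evaluated at $g_v^{-1}g_{v'}$.

To apply (14), divide the rows into five classes of nearly equal size. Each occupation-number component of $\xi_v$ has at most two occupied bonds. Thus $\xi_v$ is a sum of at most $16$ orthogonal pieces, each of which is empty on at least three whole classes. Accordingly, $\Psi$ is a sum of at most $16^V$ product vectors $\Psi'$ of norm at most one.

Fix $\Psi'$. Call a bond $(u,v)$ *clean* if the piece of $\xi_v$ is empty on the class of $u$. A clean bond is in the state $g_v\Omega$. Any two columns share a clean class, so both have clean bonds in at least $\lfloor V/5\rfloor-2\ge V/6$ common rows.

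In each row, choose a maximum matching of the clean bonds uniformly at random. Two given clean bonds of the row are matched with probability at least $1/V$. Each pair of columns is therefore matched at least $1/6$ times on average. For every choice of matchings, $\|\Pi_{\rm r}\Psi'\|^2$ is at most the product of the bounds (14) over the matched pairs. Taking the geometric mean over the choices gives
$$\|\Pi_{\rm r}\Psi\|\le16^V\prod_{v<v'}(1+w_{vv'})^{-1/48}\le16^VZ^{-V/96}.\tag{15}$$

**The norm $\|Q\Psi\|$.** The projection $Q_\mu$ commutes with the global action of $G$ and vanishes in degree less than $s$. Hence $\|Q\Psi\|^2$ is at most the probability $p_+$ that $L\ge s$ in the state $g_{v_0}^{-1}\Psi$.

Put $e^\eta=1+1/(2Z)$, so that $\eta\ge1/(3Z)$. Since $w_{v_0v}\le Z$, column $v$ contributes to the mean of $e^{\eta L}$ a factor at most $\exp[1+(d+2)w_{v_0v}/Z]$. Moreover $\sum_vw_{v_0v}\le Z$. Using $e^{-y}\le(k/y)^k$ with $k=V/48$, we get
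$$p_+\le e^{2V+1}e^{-s/(3Z)}\le C^V(VZ/s)^{V/48}.$$

Also, $\|Q\Psi\|^2$ is at most the probability $p_-$ that $L\le s$ in $\Psi$ itself. The geometric variables of column $v_0$ give
$$p_-\le\min\Big(1,\frac{s+1}{1+w_0(g_{v_0})}\Big)^d .$$

**Integration.** Since $\|Q\Psi\|\le(p_+p_-)^{1/4}$, the integrand of (13) is at most
$$C^V(V/s)^{V/192}\;p_-^{1/4}\prod_{v\ne v_0}(1+w_{v_0v})^{-V/192}.$$
Sum this bound over the $V$ possible values of $v_0$, and use $g_{v_0}$ and $g_{v_0}^{-1}g_v$ as integration variables. Each $v\ne v_0$ contributes at most
$$4d^2\int_0^\infty\!\!\int_0^\infty(1+w_0+w_1)^{-V/192}\,dw_0\,dw_1\le C.$$
The vertex $v_0$ contributes at most $8d^2(s+1)$. Therefore
$$|t|\le C^V\,s\,(V/s)^{V/192}.$$
For a sufficiently large absolute constant $\Lambda$, this is at most $(1+s/V)^{-V/400}$ whenever $s\ge\Lambda V$. With this choice of $\Lambda$ in Section 4.3, the Proposition is proved. ∎

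### 4.5 The limiting deviations

Write $\chi_{\lambda,\lambda'}$ for the character whose highest weight has positive part $\lambda$ and negative part $\lambda'$. Koike's formula [22] states that, for $\ell(\lambda)+\ell(\lambda')\le N$,
$$\chi_{\lambda,\lambda'}(S)=\sum_\zeta(-1)^{|\zeta|}\,\mathsf s_{\lambda/\zeta}(S)\,\mathsf s_{\lambda'/\zeta^T}(\bar S),$$
where $\mathsf s$ denotes a Schur function. Equivalently, $\chi_{\lambda,\lambda'}(S)$ is the coefficient of $\mathsf s_\lambda(x)\mathsf s_{\lambda'}(y)$ in the formal series
$$\exp\sum_{k\ge1}\frac1k\Big[p_k(x)\operatorname{tr}S^k+p_k(y)\operatorname{tr}\bar S^k-p_k(x)p_k(y)\Big],$$
where the $p_k$ are power sums.

By Lemma 1(a), the average of this series tends coefficientwise to $\exp[-p_1(x)p_1(y)]$. The coefficient of the hook $(s-j,1^j)$ in $p_1^s$ is $\binom{s-1}j$. Hence, as $V\to\infty$,
$$t(s;j,j')\longrightarrow t_\infty(s;j,j')=\frac{(-1)^s}{s!}\binom{s-1}j\binom{s-1}{j'}.\tag{16}$$

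To obtain a rate we use the polynomial method [15,16]. By Koike's formula and Lemma 1(b), for $d\ge2s$,
$$t=\frac{h(1/d)}{\prod_{k=1}^{s-1}(1-k^2/d^2)^s}.$$
Since $t$ has a finite limit, $h$ is a polynomial of degree at most $q=2s^2$, and $h(0)=t_\infty$.

Put $d_0=V_0+2q^2$. For $d\ge d_0$, the denominator lies in $[1-1/d,1]$, and (7) gives $|h(1/d)|\le|t|\le Ce^{-cs}$. Markov's inequality on $[0,1/d_0]$ reads
$$\max|h'|\le2q^2d_0\max|h| .$$
Every point of this interval is within $1/(2d_0^2)$ of some $1/d$ with $d\ge d_0$. Thus $\max|h|\le Ce^{-cs}+\frac12\max|h|$. It follows that
$$|t-t_\infty|\le Cs^8e^{-cs}/V\qquad(d\ge d_0).$$
For $d<d_0$ we have $1\le Cs^4/V$, and so $|t-t_\infty|\le(Cs^4/V)(|t|+|t_\infty|)$. Combining both cases with (7) and (16),
$$\sum_{s\ge1}\sum_{0\le j,j'<s}|t-t_\infty|\le\frac CV\sum_{s\ge1}s^{10}\Big[(1+s/V)^{-cV}+\frac{4^s}{s!}\Big]\le\frac CV.\tag{17}$$

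Each triple $(s;j,j')$ occurs in each family of (6) for at most one value of $n$. By (17), replacing $t$ with $t_\infty$ therefore changes the sequence $F(n)$ by $O(1/V)$ in $\ell^1$. The first family then gives
$$\frac{(-1)^n}{n!}\Big[\sum_j(-1)^j\binom{n-1}j\Big]^2=-\delta_{n,1}.$$
In the second family $j+j'=s-1-r$ with $r=n-N$, and Vandermonde's convolution gives $\kappa_r$. This proves (b).

The Fourier coefficients of the pair correlation are $N(N-1)$ for $n=0$ and $F(|n|)-N$ otherwise. They are summable by (4), so $R_2$ is continuous. The CUE values sum to $N^2-(2-2\cos N\theta)/\omega$. By (2) and (4), the deviations add
$$-2\cos\theta+2\cos(N\theta)\,\frac{e^\omega-1}\omega+O(1/V),$$
since the missing terms with $r\le-N$ are negligible. The total is (5), which proves (c). ∎

## 5 Conclusions

For CUE vertex-scattering matrices we have proved the numerical finding of Kottos and Schanz at all times and for arbitrary bond lengths. Away from $\tau=0$ and $\tau=1$, the form factor of the fully connected graph has no corrections at any order in $1/V$. Its leading systematic deviations are governed by the classical dynamics. The absence of orbits of period one appears directly at $n=1$, and it appears again as an oscillating peak at the Heisenberg time. Equation (6) shows that both effects come from the same averaged characters.

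We have not treated COE vertices or the energy average at fixed boundary conditions. The constants are not optimized, so the bounds make no quantitative statement about the small graphs simulated in [3].
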